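# The Limit of the Sieve for Almost-Prime k-Tuples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sieve methods produce infinitely many $n$ at which $k$ admissible linear forms all have few prime factors. Since Heath-Brown (1997), the best bound for each form has been $(2/\log2)\log k+O(1)$. This paper lowers it unconditionally to $e\log k-\frac32\log\log k+O(1)$ and shows that this is the limit of the sieve, up to the bounded term. The limit persists at any fixed level of distribution, even with complete information on any fixed number of the forms. In the same sense, the classical bound $k\log k+O(k)$ for the product of the forms cannot be improved. The proofs tilt a Poisson model of the prime factors while controlling the moments that a sieve can observe.

## 1. Introduction

Almost-primes are the standard substitute for primes in the $k$-tuples conjecture. The conjecture predicts that admissible linear forms $L_1,\dots,L_k$ are simultaneously prime infinitely often, whereas sieves only bound their numbers of prime factors. Miech (1964) showed that the product infinitely often has at most $(1+o(1))k\log k$ prime factors, and weighted sieves give $k\log k+O(k)$. Heath-Brown (1997) controlled every form at once, with at most $(2/\log 2)\log k+O(1)$ prime factors each.

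Neither leading constant has moved since. Ho and Tsang (2006) and Murty and Vatwani (2017) improved the bounded term in Heath-Brown's result. Maynard (2014) and Lewulis (2023) improved the product bound for small $k$. This paper determines how far the sieve can go in both problems. Its main unconditional result is that, for $k\ge3$ and infinitely many $n$,

$$\max_{i\le k}\Omega(L_i(n))\le e\log k-\tfrac32\log\log k+C, \tag{1}$$

where $C$ is absolute. The leading constant falls from $2.885\ldots$ to $2.718\ldots$.

The paper then constructs random $k$-tuples of integers that satisfy the sieve's moment conditions exactly, and in which some entry always has $e\log k-\frac32\log\log k-O(1)$ prime factors. A second construction forces $k\log k-O(k)$ prime factors in the product. Parity alone forces only a bounded number of prime factors per form, so the obstruction is of a different kind.

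In related work, Ramaré (2012) found many tuples whose product has $(1+o(1))k\log k$ prime factors. Lau (2026), refining Tao and Teräväinen (2025), proved that infinitely many $n$ satisfy $\Omega(n+j)\le C\log j$ for all $j\ge2$. That result treats infinitely many shifts with an unspecified constant, and it neither implies nor follows from (1).

Section 2 describes the Poisson model, and Section 3 lists the assumptions and quoted results. Section 4 gives the upper bound, Section 5 the limits of the sieve, and Section 6 the applications. Section 7 concludes. The main proofs are in Appendix A and the random walk estimates in Appendix B.

As for notation, $\Omega$ and $\omega$ count prime factors with and without multiplicity. An integer is $y$-rough if it has no prime factor below $y$. Its $y$-smooth part is its largest divisor composed of primes below $y$. We write $\mathbb N=\{0,1,\dots\}$, and $\varepsilon_j$ is the $j$th unit vector. Terms $o(1)$ refer to $x\to\infty$ with everything else fixed. Implied constants are absolute, except in (BV), (BU) and the proof of Proposition 2, where they may depend on the fixed data.

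## 2. Tilting the Poisson Model

Fix $\delta\in(0,\frac12]$ and an integer $J$, and put

$$t_j=\delta e^{j-J},\qquad I_j=\{p:\ x^{t_{j-1}}\le p<x^{t_j}\}\quad(1\le j\le J).$$

By Mertens' theorem, $\sum_{p\in I_j}1/p\to1$. The numbers $a_1,\dots,a_J$ of prime factors of an integer in these ranges are therefore modelled by independent Poisson variables of mean 1. Denote this law by $P$ and its expectation by $E$.

Let $Q$ be the exponentially tilted law under which the $a_j$ are independent Poisson variables of mean $e$. Then $W_j=a_1+\dots+a_j-ej$ is a centred random walk under $Q$, and on the first $j$ coordinates

$$dP/dQ=e^{-j-W_j}. \tag{2}$$

A sieve can remove all prime factors below about $x^{1/k}$, which leaves $J\approx\log k$ ranges. At range $j$ it can impose conditions on about $1/t_j\approx ke^{-j}$ of the forms. By (2), this is, up to powers of $j$, the number of forms with $W_j\approx0$. So the sieve can remove the forms that run ahead of speed $e$, and no others.

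### 2.1. Relation to other methods

The weights used here are Selberg squares, and truncating a product weight goes back to Maynard (2015) and Tao (see Polymath, 2014). The difference is that each factor restricts the whole path $(W_j)$ of a form.

The barrier method and the coefficient $\frac32$ come from branching random walks (Bramson, 1978; Addario-Berry and Reed, 2009; Hu and Shi, 2009). Appendix B uses the estimates of Aïdékon and Shi (2010). The same two constants appear in the model of Pratt trees of Ford, Konyagin and Luca (2010) and Addario-Berry and Ford (2013).

Showing a sieve's limits by matching its moments is due to Selberg (1991); see also Ford (2005). For unbiased bits, distributions of the kind in Lemma 2 below were obtained by Boppana, Håstad, Lee and Viola (2019).

### 2.2. An example

Let $N$ be Poisson with mean $\log k$. For $z>1$ we have $P(N\ge r)\le k^{z-1}z^{-r}$, which equals $1/k$ at $r=(z/\log z)\log k$. Heath-Brown weights each form by the divisor function, which corresponds to $z=2$. The best choice is $z=e$. This explains the leading term of (1), but not the second term or the optimality.

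## 3. Setup and Assumptions

**ASSUMPTIONS I.** Let $k\ge2$ and $L_i(n)=g_in+b_i$, with integers $g_i>0$ and $b_i$.

i. **(ADM)** The forms are distinct, and their product has no fixed prime divisor.

ii. **(NORM)** There is a $w>k$ such that the prime factors of each $g_i$ are exactly the primes $p\le w$. For $p>w$ the forms have distinct roots modulo $p$. Moreover, $\prod_{u\le p<v}(1-k/p)^{-1}\le2(\log v/\log u)^k$ whenever $w<u<v$.

NORM costs nothing. Take $w$ large, and restrict $n$ to a class modulo $\prod_{p\le w}p$ on which every form is coprime to that modulus.

### 3.1. Quoted results

**(FL)** *Fundamental lemma* (Friedlander and Iwaniec, 2010, Lemma 6.8, with $K=2$). Let $s\ge9k+8$. There are weights $|\lambda^\pm_d|\le1$, supported on squarefree $d\le y^s$ composed of primes below $y$, such that

$$\sum_{d\mid m}\lambda_d^-\le\mathbf 1[m\text{ is }y\text{-rough}]\le\sum_{d\mid m}\lambda_d^+.$$

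Suppose $g$ is multiplicative, $0\le g(p)<1$, and $\prod_{u\le p<v}(1-g(p))^{-1}\le2(\log v/\log u)^k$ for $2\le u<v$. Then both sums $\sum_d\lambda_d^\pm g(d)$ lie between $\frac12$ and $\frac32$ times $\prod_{p<y}(1-g(p))$.

**(BV)** *Bombieri–Vinogradov theorem for convolutions* (Motohashi, 1976; see Polymath, 2014, Theorem 2.8, and Lewulis, 2018, §1.2). We use the following form, obtained by the usual subdivision into short ranges. Let $\varrho$ be the convolution of $\mathbf 1_{I_j}$ with a bounded sequence. For fixed $B$, uniformly in $x\le X\le x^3$ and $X<X'\le2X$,

$$\sum_{q\le x^{1/3}}\tau(q)^k\max_{(c,q)=1}\Big|\sum_{\substack{X<m\le X'\\ m\equiv c\,(q)}}\varrho(m)-\frac1{\varphi(q)}\sum_{\substack{X<m\le X'\\(m,q)=1}}\varrho(m)\Big|\ll\frac X{(\log x)^{B}}.$$

**(BU)** *Buchstab's theorem* (Montgomery and Vaughan, 2007, §7.2). Let $u=\log X/\log y$ lie in a fixed compact subset of $[2,\infty)$. Then $(X,2X]$ contains $(\varpi(u)+o(1))X/\log y$ integers that are $y$-rough. Here $\varpi$ is Buchstab's function, and $|e^\gamma\varpi(u)-1|\le C/u$ with $C$ absolute.

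## 4. The Upper Bound

Throughout this section $\delta=\frac12$. The first step is a set of paths that end low and rarely touch the boundary of the set.

**Lemma 1.** *For large $J$ there is a set $\mathcal G_J\subset\mathbb N^J$, closed under decreasing coordinates, on which $W_J\le-\frac32\log J$, and for which*

$$P(\mathcal G_J)\ge\tfrac13,\qquad\sum_{j\le J}e^j\,P(a\in\mathcal G_J,\ a+\varepsilon_j\notin\mathcal G_J)\ll1.$$

*Proof.* See Appendix B.

Define the energy of $f\in L^2(P)$ by

$$\mathcal E(f)=\sum_jt_j\,E\big(f(a+\varepsilon_j)-f(a)\big)^2.$$

For $k$ forms the model has independent count vectors $a^1,\dots,a^k$. Give the variable $a^i_j$ weight $t_j$. A polynomial of weighted degree below $\theta$ then corresponds to a divisor sum of level $x^\theta$.

**Proposition 1.** *Let $Ef_i^2=1$ for $i\le k$, and let $\mathcal E=\sum_i\mathcal E(f_i)<\infty$. There is a polynomial $\Psi(a^1,\dots,a^k)$ of weighted degree below $\frac1{10}$ with*

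$$E\Psi^2\ge1-20\mathcal E,\qquad\sum_{i\le k}E\big[\Psi^2;\ f_i(a^i)=0\big]\le10\mathcal E.$$

*Proof.* See Appendix A.

The second bound loses no factor of $k$, which is what gives a bounded error term in (1).

To pass to the integers, let $N^i_j(n)$ be the number of primes in $I_j$ dividing $L_i(n)$. Put $y=x^{t_0}$ and $V=\prod_{w<p<y}(1-k/p)$. Let $\mathcal N$ be the set of $n\in(x,x^2]$ for which every $L_i(n)$ is $y$-rough and has no repeated prime factor below $x^{1/2}$.

**Proposition 2.** *Suppose that Assumptions I hold and that $t_0\le1/(200k)$. Let $\Psi$ be a fixed polynomial of weighted degree below $\frac1{10}$. Then*

$$\sum_{n\in\mathcal N}\frac{\Psi(N(n))^2}{n}\ge\big(\tfrac12E\Psi^2-o(1)\big)V\log x. \tag{3}$$

*For each $i$ and each fixed non-zero $a\in\mathbb N^J$,*

$$\sum_{n\in\mathcal N,\ N^i(n)=a}\frac{\Psi(N(n))^2}{n}\le\big(9E[\Psi^2;\,a^i=a]+o(1)\big)V\log x. \tag{4}$$

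*Proof.* See Appendix A.

The main theorem allows a different bound for each form.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $L_1,\dots,L_k$ satisfy ADM, and let $\ell_1,\dots,\ell_k\ge1$ satisfy $\sum_ie^{-\ell_i}\le1$. Then there are infinitely many $n$ such that*

$$\Omega(L_i(n))\le e\ell_i-\tfrac32\log\ell_i+C\qquad\text{for all }i\le k.$$

*Proof.* See Appendix A.

## 5. Limits of the Sieve

Let $M=(M_1,\dots,M_k)$ consist of independent uniform integers in $(x,2x]$. This is the model from which a sieve takes its main terms.

**Definition.** Let $A\ge1$. A *test of order $A$* is a function

$$T(m_1,\dots,m_k)=G\cdot\prod_{i\in U}\phi_i(m_i)\prod_{i\notin U}\mathbf 1[d_i\mid m_i],\qquad|U|\le A,\quad\prod_{i\notin U}d_i\le x^A.$$

The $\phi_i$ are arbitrary functions, and $G$ is an arbitrary function of the $x^{1/k}$-smooth parts of all the $m_i$.

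Tests with $U=\emptyset$ give the sieve axioms at level $x^A$. Those with $|U|=1$ cover information of Bombieri–Vinogradov or Elliott–Halberstam type. Larger $U$ amounts to granting the prime tuples conjecture for $|U|$ forms. The inputs to Theorem 1 are of this kind with $A=1$.

The construction rests on two lemmas. The first removes the lower tail of a sum without changing low-order marginals.

**Lemma 2.** *Let $\xi_1,\dots,\xi_k$ be independent with finite ranges. Let $Y_i=Y_i(\xi_i)\in[0,B]$ and $\mu=\sum_iEY_i$, and let $r\ge1$ be an integer. There is a joint law with the same marginals on every set of at most $r$ coordinates, under which always*

$$\textstyle\sum_iY_i\ge\mu-5\sqrt{rB\mu},\qquad\text{and hence}\qquad\sqrt{\sum_iY_i}\ge\sqrt\mu-5\sqrt{rB}.$$

*Proof.* See Appendix A.

The second supplies a set of high-ending paths whose conditional probability is never large. Write $j^*=\min(j,J-j)$.

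**Lemma 3.** *There are absolute constants $C_1,C_2$ such that, for large even $J$, some $\mathcal T\subset\mathbb N^J$ satisfies:*

(a) *$W_J\ge-\frac32\log J-C_1$ and $\sum_ja_je^{j-J}\le C_2$ on $\mathcal T$;*

(b) *$P(\mathcal T)\gg e^{-J}$;*

(c) *$P(\mathcal T\mid a_1,\dots,a_j)\ll e^{j-J}(1+j^*)^{-4}$ for $1\le j\le J$ and all $a_1,\dots,a_j$.*

*Proof.* See Appendix B.

**Theorem 2.** *There is an absolute constant $C$ such that the following holds for $A\ge1$, $k\ge k_0(A)$ and $x\ge x_0(A,k)$. There are random vectors $M'$ and $M''$ of integers in $(x,2x]$ with*

$$ET(M')=ET(M'')=ET(M)$$

*for every test $T$ of order $A$, and such that always*

$$\max_i\Omega(M'_i)\ge e\log(k/A)-\tfrac32\log\log k-C,\qquad\sum_i\Omega(M''_i)\ge k\log(k/A)-Ck.$$

*Proof.* See Appendix A.

A sieve proof exhibits a linear combination of tests that has positive mean and is non-positive outside the target set. By Theorem 2, no such combination exists for a target below either bound. The proof is conditional on the $x^{1/k}$-smooth parts, so their joint law may be replaced by any other, including one with the local densities of a given admissible tuple.

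## 6. Application to Almost-Prime Tuples

Taking $\ell_i=\log k$ in Theorem 1 gives (1). Since $\tau\le2^\Omega$, the same $n$ satisfy

$$\max_i\tau(L_i(n))\ll k^{e\log2},\qquad e\log2=1.884\ldots,$$

whereas the earlier arguments gave the exponent 2.

Taking $\ell_i=1+\log(i+2)+2\log\log(i+2)$ gives a bound that does not depend on $k$. For infinitely many $n$,

$$\Omega(L_i(n))\le e\log(i+2)+4\log\log(i+2)+C\qquad(1\le i\le k).$$

For the product, Theorem 2 shows that $k\log k+O(k)$ is the limit of the sieve. The preprint of Franze (2011) announces $\frac12k\log k+O(k)$ by a weighted sieve, which is incompatible with this. The discrepancy appears to lie in its Section 4. There the coefficient $\zeta_{rs}$ is treated as non-zero for primes $s>z'$, although $\zeta$ is supported on divisors of $P(z')$. Restoring those primes adds $\frac12k\log k$ to the leading term. Maynard (2014) also gives $k\log k$ as the best known asymptotic bound.

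## 7. Conclusion

The paper improves the 1997 bound for almost-prime $k$-tuples and identifies the limit of the sieve as $e\log k-\frac32\log\log k+O(1)$. Multiplying the exponent of distribution by a constant changes only the bounded term. The constant $C$ has not been computed, so no numerical record for small $k$ is claimed. Theorem 2 concerns the information available to a sieve, and does not exclude arguments that use other correlations among many forms.

## Appendix A. Proofs of the Main Results

### A.1. Proof of Proposition 1

The orthonormal Charlier polynomials $C_0,C_1,\dots$ for the Poisson law of mean 1 satisfy $C_r(a+1)-C_r(a)=\sqrt r\,C_{r-1}(a)$. Their products $C_\alpha$, $\alpha\in\mathbb N^J$, form an orthonormal basis of $L^2(P)$. With $|\alpha|=\sum_jt_j\alpha_j$, Parseval's identity gives

$$\mathcal E(f)=\sum_\alpha|\alpha|\hat f(\alpha)^2.$$

Choose $\alpha^1,\dots,\alpha^k$ independently, with probabilities $\hat f_i(\alpha^i)^2$. Put $u_i=|\alpha^i|$ and $u=\sum_iu_i$, so that $u_i$ has mean $\mathcal E(f_i)$. With $\chi(v)=\max(1-10v,0)$, define

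$$\Psi=\sum_{\alpha^1,\dots,\alpha^k}\chi(u)\prod_i\hat f_i(\alpha^i)C_{\alpha^i}(a^i).$$

This is a finite sum of weighted degree below $\frac1{10}$. Its squared norm is the mean of $\chi(u)^2\ge1-20u$, which proves the first bound.

Define $\Psi_i$ in the same way, with $\chi(u-u_i)$ in place of $\chi(u)$. The sum over $\alpha^i$ now factors out as $f_i(a^i)$, so $\Psi_i$ vanishes wherever $f_i(a^i)=0$. Also

$$(\chi(u)-\chi(u-u_i))^2\le\min(1,10u_i)^2\le10u_i.$$

Hence $E[\Psi^2;f_i(a^i)=0]\le E(\Psi-\Psi_i)^2\le10\,\mathcal E(f_i)$. Summing over $i$ completes the proof. ∎

### A.2. Proof of Proposition 2

For large $x$ we have $L_i(n)\le x^3$. So all counts are at most $3/t_0$, and $\Psi(N(n))$ is bounded. Also $V\asymp(\log x)^{-k}$. The $n$ for which some $L_i(n)$ has a repeated prime factor in $[y,x^{1/2})$ have total weight $\sum1/n\ll(\log x)/y+x^{-1/2}$, which is negligible. We use the weights of (FL) at level $x^{1/10}=y^s$, where $s\ge20k\ge9k+8$.

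Write $\Psi^2$ as a linear combination of products

$$\prod_{i,j}\binom{a^i_j}{\alpha^i_j},\qquad\sum_{i,j}t_j\alpha^i_j<\tfrac15.$$

The mean of such a product in the model is $\prod1/\alpha^i_j!$. Evaluated at $N(n)$, it counts the tuples $(d_1,\dots,d_k)$ with $d_i\mid L_i(n)$, where $d_i$ is a product of $\alpha^i_j$ distinct primes from each $I_j$. These tuples have $\prod d_i\le x^{1/5}$, and by NORM only pairwise coprime tuples occur. Over such tuples, Mertens' theorem gives

$$\sum\frac1{d_1\cdots d_k}\to\prod_{i,j}\frac1{\alpha^i_j!}, \tag{5}$$

and the same holds with $\varphi(d_i)$ in place of $d_i$.

*Proof of (3).* Since $\Psi^2\ge0$, we may replace the roughness condition by $\sum_{d\mid\prod L_i(n)}\lambda_d^-$. Only $d$ composed of primes in $(w,y)$ contribute. Each choice of $(d,d_1,\dots,d_k)$ puts $n$ in $k^{\omega(d)}$ classes modulo $q=dd_1\cdots d_k\le x^{3/10}$. On each class, $\sum1/n=(\log x)/q+O(1/x)$. The errors total $O(x^{-1/2})$. By (5), the main term is

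$$\big(E\Psi^2+o(1)\big)\log x\sum_d\lambda_d^-\frac{k^{\omega(d)}}d.$$

By (FL), the last sum lies in $[V/2,3V/2]$. This proves (3).

*Proof of (4).* Choose $j$ with $a_j\ge1$. Let $\mathcal S$ be the set of $y$-rough integers whose counts in $I_1,\dots,I_J$, with multiplicity, are $a-\varepsilon_j$. Put

$$\varrho=a_j^{-1}\,\mathbf 1_{I_j}*\mathbf 1_{\mathcal S}.$$

Then $0\le\varrho\le1$, and $\varrho(L_i(n))=1$ for every $n$ counted in (4). Mertens' theorem gives

$$\sum_{m\le x^3}\frac{\varrho(m)}m\le\frac{1+o(1)}{\prod_la_l!}\prod_{x^{1/2}\le p\le x^3}\Big(1-\frac1p\Big)^{-1}=\Big(\frac3{t_0}+o(1)\Big)P(a), \tag{6}$$

because the product tends to 6 and $P(a)=2t_0/\prod_la_l!$.

Let $\Psi_a$ be $\Psi$ with $a^i$ set equal to $a$. The left side of (4) is at most

$$\sum_{x<n\le x^2}\frac{\varrho(L_i(n))}{n}\,\Psi_a(N(n))^2\sum_{d\mid\prod_{l\ne i}L_l(n)}\lambda_d^+.$$

Expand $\Psi_a^2$ as above, and put $m=L_i(n)$, so that $1/n=g_i/(m-b_i)$. By NORM, each choice of $d$ and $(d_l)_{l\ne i}$ puts $m$ in $(k-1)^{\omega(d)}$ reduced classes modulo

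$$q=g_id\prod_{l\ne i}d_l\le x^{1/3}.$$

Each $q$ arises a bounded number of times. Apply (BV) on dyadic ranges, with partial summation. The total error is smaller than any power of $1/\log x$. Since $\varrho$ is supported on $y$-rough integers, dropping the condition $(m,q)=1$ from the main terms costs only $(\log x)^{O(1)}/y$.

The density for $\lambda^+$ is now $(k-1)/(p-1)\le k/p$, so (FL) applies. Using (5) and (6), we obtain the upper bound

$$\frac{g_i}{\varphi(g_i)}\cdot\frac3{t_0}P(a)\cdot\big(E\Psi_a^2+o(1)\big)\cdot\frac32\prod_{w<p<y}\Big(1-\frac{k-1}{p-1}\Big)+o(V\log x).$$

Finally,

$$\frac{g_i}{\varphi(g_i)}\prod_{w<p<y}\Big(1-\frac{k-1}{p-1}\Big)=V\prod_{p<y}\Big(1-\frac1p\Big)^{-1}\sim e^\gamma t_0V\log x.$$

Since $\frac92e^\gamma<9$ and $P(a)E\Psi_a^2=E[\Psi^2;a^i=a]$, this proves (4). ∎

### A.3. Proof of Theorem 1

We may assume NORM. Put $J_i=\lceil\ell_i\rceil+C_0$ and $J=\max_iJ_i$, where $C_0$ is a large absolute integer. Since $\max_i\ell_i\ge\log k$, we have $t_0\le1/(200k)$.

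Let $\mathcal H_i\subset\mathbb N^J$ consist of the vectors whose first $J-J_i$ coordinates vanish and whose last $J_i$ coordinates lie in $\mathcal G_{J_i}$. It contains $0$. Let $f_i=\mathbf 1_{\mathcal H_i}/\sqrt{P(\mathcal H_i)}$.

Each $j\le J-J_i$ contributes exactly $t_j$ to $\mathcal E(f_i)$, and these terms sum to $O(e^{-J_i})$. By Lemma 1, the remaining $j$ also contribute $O(e^{-J_i})$. Hence $\sum_i\mathcal E(f_i)\ll e^{-C_0}$, which is at most $10^{-3}$ for large $C_0$.

Take $\Psi$ from Proposition 1. From (3), subtract (4) for every $i$ and for the finitely many $a\notin\mathcal H_i$ that can occur. This gives

$$\sum_{\substack{n\in\mathcal N\\N^i(n)\in\mathcal H_i\ \forall i}}\frac{\Psi(N(n))^2}n\ge\big(0.49-0.09-o(1)\big)V\log x>0.$$

For any $n$ in this sum, $L_i(n)$ has at most $eJ_i-\frac32\log J_i$ prime factors below $x^{1/2}$, and at most six others. Since $x$ is arbitrarily large, the theorem follows. ∎

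### A.4. Proof of Lemma 2

By scaling, take $B=1$. We may assume $\mu>0$. Put $S=\sum_iY_i$, $u=5\sqrt{r\mu}$ and $\mathcal K=\{S\ge\mu-u\}$, which is non-empty.

Suppose the required law does not exist. By separation in finite dimensions, there is a function $\theta$, a sum of functions of at most $r$ coordinates each, with $\theta\le0$ on $\mathcal K$ and $E\theta>0$. Normalize so that $E|\theta|=1$. Then

$$E[|\theta|;\,S<\mu-u]>\tfrac12. \tag{7}$$

Let $R_\rho$ be the averaging operator that keeps each coordinate with probability $\rho$ and resamples it otherwise. It is positive and self-adjoint. At each point, $R_\rho\theta$ is a polynomial in $\rho$ of degree at most $r$, and $R_1\theta=\theta$. We use the standard device of extrapolating in $\rho$. Lagrange's formula at the nodes $\rho_l=l/(2r)$, $0\le l\le r$, gives

$$\theta=\sum_lc_lR_{\rho_l}\theta,\qquad\sum_l|c_l|\le\sum_l\frac{(2r)^r}{l!\,(r-l)!}=\frac{(4r)^r}{r!}\le(4e)^r.$$

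Let $\lambda>0$ and $\lambda'=1-e^{-\lambda}$, so that $0\le\lambda-\lambda'\le\lambda^2/2$. By convexity, $e^{-\lambda v}\le1-\lambda'v$ on $[0,1]$. Therefore

$$R_\rho e^{\lambda(\mu-S)}\le e^{\lambda\mu}\prod_i\big(1-\lambda'(\rho Y_i+(1-\rho)EY_i)\big)\le e^{\lambda^2\mu/2}e^{\rho\lambda'(\mu-S)}.$$

Put $\Lambda=\max\big(1,E|\theta|e^{\lambda(\mu-S)}\big)$. At each node, $\rho_l\lambda'/\lambda\le\frac12$. Self-adjointness and Jensen's inequality now give

$$\Lambda\le(4e)^re^{\lambda^2\mu/2}\Lambda^{1/2},\qquad\text{so}\qquad\Lambda\le(4e)^{2r}e^{\lambda^2\mu}.$$

With $\lambda=u/(2\mu)$, Markov's inequality bounds the left side of (7) by $(16e^2e^{-25/4})^r<\frac12$. This is a contradiction.

The square-root form is trivial if $\mu\le25r$. Otherwise it follows from $(\sqrt\mu-5\sqrt r)^2\le\mu-5\sqrt{r\mu}$. ∎

### A.5. Proof of Theorem 2

Take a small absolute constant $\delta\le\min(\frac1{12},\frac1{4C_2})$ and then a large absolute constant $K$. Let $J$ be the largest even integer with $t_0=\delta e^{-J}\ge KA/k$. Thus $J=\log(k/A)+O(1)$.

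Let $s_j(m)$ be the $x^{t_j}$-smooth part of $m$. Put $N_j(m)=\Omega(s_j(m)/s_{j-1}(m))$.

*Step 1: conditional probabilities.* Suppose that $j<j'\le J$, that $s\le x^{1/2}$ is a possible value of $s_j$, and that $\sum_{j<l\le j'}a_lt_l\le\frac14$. Then, uniformly in $s$,

$$\Pr\big(N_l(M_i)=a_l\text{ for }j<l\le j'\ \big|\ s_j(M_i)=s\big)=\big(1+O(t_{j'})+o(1)\big)\prod_{j<l\le j'}\frac{e^{-1}}{a_l!}. \tag{8}$$

Indeed, the conditioning event counts the $x^{t_j}$-rough integers in $(x/s,2x/s]$. The joint event counts the $x^{t_{j'}}$-rough integers in $(x/ss',2x/ss']$, summed over the $s'\le x^{1/4}$ with the prescribed counts. Apply (BU) to both. Then use $\sum1/s'\to\prod1/a_l!$ and $t_j/t_{j'}=e^{j-j'}$. For small $\delta$ and large $x$, the first factor on the right of (8) lies in $[\frac12,2]$.

*Step 2: a construction that preserves all tests.* Draw the parts $s_0$ from their law under $M$. For $j=1,\dots,J$, the model makes the $k$ parts $s_j$ conditionally independent given the parts $s_{j-1}$. Replace this conditional law by any law with the same marginals on sets of at most

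$$r_j=\lfloor2A/t_{j-1}\rfloor$$

coordinates. The choice may depend on the whole history. Finally, given the parts $s_J$, complete the integers as in the model.

Write a test as $T=G\prod_i\tau_i(m_i)$. Since $t_0\ge1/k$, the factor $G$ is determined at stage 0. Put

$$T_j=G\prod_iE[\tau_i(M_i)\mid s_j(M_i)],$$

viewed as a function of the parts $s_j$. At most $A/t_{j-1}$ of the $d_i$ have a prime factor of size at least $x^{t_{j-1}}$. So all but at most $r_j$ of the $\tau_i$ are determined at stage $j-1$.

Under the new law, the conditional mean of $T_j$ given stage $j-1$ is therefore $T_{j-1}$. The conditional mean of $T$ given stage $J$ is $T_J$. Hence the mean of $T$ is unchanged.

*Step 3: the vector $M'$.* If some coordinate has $s_0>x^{1/4}$, it already has at least $1/(4t_0)\gg k/A$ prime factors. This suffices for large $k$, and in that case we change nothing.

Otherwise, let $h_j(m)$ be the model probability that $(N_1,\dots,N_J)\in\mathcal T$, given that the $x^{t_j}$-smooth part is $s_j(m)$. If $h_j(m)>0$, Lemma 3(a) gives $s_j(m)\le x^{1/2}$. So (8) applies to every continuation in $\mathcal T$, and Lemma 3 yields

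$$h_0\gg e^{-J},\qquad h_j\le H_j:=C_3e^{j-J}(1+j^*)^{-4}\quad(1\le j\le J),$$

with $C_3$ absolute. Let $Z_j$ be the sum of $h_j$ over the $k$ coordinates. Then $Z_0\gg ke^{-J}\ge KA$.

In the model, the conditional mean of $Z_j$ given stage $j-1$ is $Z_{j-1}$. At stage $j$, use the law of Lemma 2 with $r=r_j$ and $B=H_j$. It gives, always,

$$\sqrt{Z_j}\ge\sqrt{Z_{j-1}}-5\sqrt{r_jH_j}.$$

Since $r_jH_j\ll A(1+j^*)^{-4}$, the total loss over all stages is $O(\sqrt A)$. For large $K$ we conclude that $Z_J>0$.

But $Z_J$ is the number of coordinates whose count vector lies in $\mathcal T$. Such a coordinate has at least $eJ-\frac32\log J-C_1$ prime factors, as required.

*Step 4: the vector $M''$.* Put $c_j=1+j^*$, so that $\sum_jc_jt_j\le3\delta\le\frac14$. Define

$$Y_j(m)=\begin{cases}\min(N_j(m),c_j)&\text{if }s_{j-1}(m)\le x^{1/2},\\1&\text{otherwise.}\end{cases}$$

We claim that $\Omega(m)\ge\sum_jY_j(m)$. This is clear if $s_{J-1}(m)\le x^{1/2}$. Otherwise, let $l\ge0$ be least with $s_l(m)>x^{1/2}$. From $s_l(m)$ remove $Y_j(m)$ primes of $I_j$ for each $1\le j\le l$. Their product is at most $x^{1/4}$. What remains exceeds $x^{1/4}$, so it has at least

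$$\frac1{4t_l}\ge J-l=\sum_{j>l}Y_j(m)$$

prime factors. This proves the claim.

By (8), the conditional mean of $Y_j$ given stage $j-1$ is at least $1-O(t_j+1/c_j!)$ for large $x$. These errors have a bounded sum. At stage $j$, use Lemma 2 with $r=r_j\ll ke^{-j}$, $B=c_j$ and $\mu\le kc_j$. The loss is at most

$$5c_j\sqrt{kr_j}\ll k(1+j)e^{-j/2}.$$

Summing over $j$ gives $\sum_i\Omega(M_i'')\ge kJ-O(k)$. ∎

## Appendix B. Auxiliary Results

### B.1. Random walk estimates

The following facts about the centred walk $W$ under $Q$ are in the appendix of Aïdékon and Shi (2010). For $n\ge0$, $u\ge0$ and real $v$,

$$Q(W_n\in[v,v+1])\ll(1+n)^{-1/2},\qquad Q(\pm W_j\le u\ \forall j\le n)\ll(1+u)(1+n)^{-1/2}. \tag{9}$$

The last lemma of that appendix, applied to $-W$, gives a constant $C_1$ with the following property. For large even $J$ and $\eta=\frac32\log J$,

$$Q\big(W_j\le0\ \text{for } j\le\tfrac J2,\quad W_j\le-\eta\ \text{for }\tfrac J2<j\le J,\quad W_J\ge-\eta-C_1\big)\gg J^{-3/2}. \tag{10}$$

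We use their splitting argument repeatedly. Let the events $F$ and $F'$ depend on the first and last $\lfloor n/3\rfloor$ steps of an $n$-step walk, respectively. Apply the first bound in (9) to the middle steps. For any interval $I$ this gives

$$Q(F\cap F'\cap\{W_n\in I\})\ll(1+|I|)(1+n)^{-1/2}Q(F)Q(F'). \tag{11}$$

The last steps, read backwards, form a walk with the same law. So for $u,v\ge0$,

$$Q(W_j\le u\ \forall j\le n,\ \ u-v-1\le W_n\le u-v)\ll(1+u)(1+v)(1+n)^{-3/2}. \tag{12}$$

We also need a bound for a curved boundary:

$$Q\big(W_j\ge-1-3\log(1+j)\ \forall j\le n\big)\ll(1+n)^{-1/2}. \tag{13}$$

To prove it, let the minimum over $[0,n]$ be attained at time $l$. The first $l$ steps, read backwards, stay non-positive and end within $O(\log(2+l))$ of zero. The remaining steps form a walk that stays non-negative. By (12) and (9), the probability in (13) is

$$\ll\sum_{l\le n}\log^2(2+l)\,(1+l)^{-3/2}(1+n-l)^{-1/2}\ll(1+n)^{-1/2}.$$

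### B.2. Proof of Lemma 1

Put

$$\beta_l=\min\Big(0,\ 3\log\frac{J+1-l}{\sqrt J}\Big),\qquad\mathcal G_J=\{W_l\le\beta_l\ \text{ for }1\le l\le J\}.$$

This set is closed under decreasing coordinates, and $\beta_J=-\frac32\log J$.

By (2), $P(W_l>\beta_l)\le e^{-l-\beta_l}$. Also $\beta_l=0$ unless $l>J+1-\sqrt J$. So these probabilities sum to at most $1/(e-1)$ plus a term that vanishes as $J\to\infty$. Hence $P(\mathcal G_J)\ge\frac13$ for large $J$.

If $a\in\mathcal G_J$ and $a+\varepsilon_j\notin\mathcal G_J$, then for some $l\ge j$ the event

$$F_l=\{W_m\le\beta_m\ \forall m\le l,\ \ W_l>\beta_l-1\}$$

occurs. On $F_l$, the first third of the walk is non-positive. The last third, read backwards, satisfies

$$W_l-W_{l-v}\ge\beta_l-1-\beta_{l-v}\ge-1-3\log(1+v).$$

By (9), (11) and (13), $Q(F_l)\ll l^{-3/2}$. Then (2) gives $P(F_l)\ll e^{-l-\beta_l}l^{-3/2}$. The sum in the lemma is therefore

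$$\ll\sum_le^lP(F_l)\ll\sum_ll^{-3/2}+\sum_{l>J+1-\sqrt J}(J+1-l)^{-3}\ll1.\qquad∎$$

### B.3. Proof of Lemma 3

Put $D_j=-W_j$ for $j\le J/2$, and $D_j=-W_j-\eta$ for $j>J/2$. The event in (10) is

$$\mathcal T_0=\{D_j\ge0\ \forall j,\ \ D_J\le C_1\}.$$

For $u\ge0$, let $\pi_j(u)$ be the $Q$-probability that $D_l\ge0$ for $l\le j$ and $D_j\in[u,u+1)$. Let $\sigma_j(u)$ be the supremum of $Q(\mathcal T_0\mid a_1,\dots,a_j)$ over such initial paths.

For $1\le j\le J/2$,

$$\pi_j(u)\ll(1+u)j^{-3/2},\qquad\sigma_j(u)\ll(1+u)J^{-3/2}. \tag{14}$$

The first bound is (12). The second follows from (11) and (9): the remaining walk stays below $u+1$, and its last third, read backwards, stays above $-C_1$.

For $j>J/2$,

$$\pi_j(u)\ll(1+u+\log(2+j^*))J^{-3/2},\qquad\sigma_j(u)\ll(1+u)(1+j^*)^{-3/2}. \tag{15}$$

Here the second bound is (12). For the first, apply (11) to the walk up to time $j$. Its first third is non-positive. Its last third, read backwards, stays above $-u-1$ if $j>3J/4$, and above $-u-1-\eta$ otherwise. In the latter case $\eta\ll\log(2+j^*)$.

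Summing $\pi_j(u)\sigma_j(u)$ over integers $u$ gives

$$Q\big(\mathcal T_0,\ D_j<8\log(2+j^*)\big)\ll\log^3(2+j^*)\,(1+j^*)^{-3/2}J^{-3/2}.$$

For a large absolute constant $j_0$, the sum of this over $j^*\ge j_0$ is at most $Q(\mathcal T_0)/4$, by (10).

Next, the Poisson identity gives $E_Q[a_j;\mathcal T_0]=e\,Q(a+\varepsilon_j\in\mathcal T_0)$. The last event implies $D_l\ge0$ for all $l$ and $D_J\le C_1+1$. By (11) and (9), it has probability $O(J^{-3/2})$. Markov's inequality then gives, for a large absolute $C_2$,

$$Q\Big(\mathcal T_0,\ \sum_ja_je^{j-J}>C_2\Big)\le Q(\mathcal T_0)/4.$$

Let $\mathcal T$ be $\mathcal T_0$ with these two exceptional sets removed. Then (a) holds, and $Q(\mathcal T)\gg J^{-3/2}$. On $\mathcal T$, (2) gives $dP/dQ\ge e^{-J}J^{3/2}$, which proves (b).

For (c), we may suppose that $(a_1,\dots,a_j)$ extends to an element of $\mathcal T$. Apply (2) to the remaining steps:

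$$P(\mathcal T\mid a_1,\dots,a_j)\le e^{j-J}\,e^{\eta+C_1+W_j}\,Q(\mathcal T_0\mid a_1,\dots,a_j).$$

If $j\le J/2$, then (14) bounds this by $O\big(e^{j-J}(1+D_j)e^{-D_j}\big)$. If $j>J/2$, it is at most $e^{j-J}e^{C_1-D_j}$. In both cases it is $O(e^{j-J}e^{-D_j/2})$. Since $D_j\ge0$ always, and $D_j\ge8\log(2+j^*)$ whenever $j^*\ge j_0$, this proves (c). ∎
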